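\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ch}{\mathrm{ch}}
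\newcommand{\rank}{\mathrm{rank}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title[Existence and counting of stable objects]{Existence and counting of Bridgeland stable objects on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension at least two, equipped with one of Li's stability conditions of large but fixed volume.
We prove that all sufficiently large classes in an open cone of the numerical Grothendieck group are represented by stable objects.
It follows that the number of stable classes of mass at most $R$ grows like $R^\rho$ in every sector of phases, where $\rho$ is the rank of this group.
As an application, we show that almost every Teichm\"uller geodesic in the distinguished component diverges, so that Smith's finite volume hypothesis fails there.
\end{abstract}

\maketitle

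\section{Introduction}
This article is about the set of numerical classes of Bridgeland stable objects on a projective variety of arbitrary dimension.

The first thing one asks of a moduli space is whether it is non-empty.
For a Calabi--Yau threefold this is the question of which charges carry BPS states, and the attractor mechanism suggests that such charges fill open cones \cite{Moo,DRY}.
There is a quantitative form of the question which comes from flat surfaces.
Stable objects are the categorical counterparts of saddle connections and closed geodesics \cite{BS,DHKK,HKK}, whose number grows quadratically with the length \cite{Mas2}.
One therefore wants to know the growth rate of
$$
N_\sigma(R):=\#\{v\in\NN(X) \ | \ v \text{ is the class of a $\sigma$-stable object}, \ |Z(v)|\le R\},
$$
where $\sigma=(Z,\PP)$ is a stability condition on a variety $X$ and $\NN(X)$ is the numerical Grothendieck group.
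The support property gives $N_\sigma(R)=O(R^\rho)$ with $\rho=\rank\,\NN(X)$, and the problem is to find a lower bound.

The problem now makes sense for every smooth projective variety $X\subset\bP^N$.
Li \cite{Li} constructed stability conditions $\sigma_{a,b}$ on $X$ with complexified K\"ahler class $(b+\sqrt{-1}a)H$ for $a\gg0$.
They have proper moduli spaces by \cite{LLL}, and they satisfy the support property on all of $\NN(X)$ by Cheng \cite{Che}.
We show that for these stability conditions the trivial upper bound is the true order of growth.

\begin{Thm}[Theorem \ref{Existence}, Corollary \ref{Count}]\label{Main}
Let $X\subset\bP^N$ be a smooth projective variety of dimension $n\ge2$.
There is a constant $a_0$ such that the following hold for $\sigma=\sigma_{a,b}$ whenever $a\ge a_0$ and $b\in\R$.
\begin{enumerate}
\item Let $\gamma\in\NN(X)_\R$ have Chern character $xH^{n-1}+yH^n$ with $x\ne0$.
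Then $\gamma$ lies in an open cone of $\NN(X)_\R$ in which all but finitely many integral classes are classes of $\sigma$-stable objects.
\item We have $N_\sigma(R)\asymp R^\rho$.
The same is true if we count only the objects with phase in a given non-empty open interval.
\end{enumerate}
\end{Thm}

The cone is open in the whole of $\NN(X)_\R$.
It thus contains classes of positive and negative rank, as well as classes which are not polynomials in divisors if $X$ has any.
For a quintic threefold, the theorem gives $N_\sigma(R)\asymp R^4$.

The abundance of stable objects has a dynamical consequence.
Smith \cite[Hypothesis 3.6]{Smi} singled out a finite volume property of a space of stability conditions, modelled on the theorem of Masur and Veech \cite{Mas,Vee}.
We decide it for the component $\Stab^\dagger(X)$ containing the $\sigma_{a,b}$.

\begin{Thm}[Theorem \ref{Diverge}, Corollary \ref{Volume}]
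If $\dim X\ge2$, then almost every orbit of the Teichm\"uller flow on $\Stab^\dagger(X)$ diverges modulo autoequivalences.
In particular, Smith's hypothesis fails for $\Stab^\dagger(X)$.
\end{Thm}

The closest earlier result to Theorem \ref{Main} is due to Athreya--Fan--Lee \cite{AFL}.
They found the leading term, of order $R^\rho$, of the number of semistable classes for a generic stability condition on a K3 surface.
Their proof rests on the complete non-emptiness criterion of Yoshioka and Bayer--Macr\`i \cite{Yos,BM}.
Such criteria exist for some other surfaces, for example $\bP^2$ \cite{LZ}, but we know of no previous determination of the growth rate for a Calabi--Yau threefold.
Comparisons with stability of sheaves in the large volume limit (see \cite{Xu}) concern a different regime, since in the counting problem the volume is fixed and the class tends to infinity.
On the dynamical side, Haiden \cite{Hai} proved that a conjectural model for the stability space of the symplectic $6$-torus has infinite volume modulo $\mathrm{Sp}(6,\Z)$.

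The difficulty in higher dimensions is that we have no workable description of the subobjects of a given object.
We get around it by building objects with two filtrations, in the spirit of Maruyama's elementary transformations \cite{Mar}.
In one filtration the object is a general vector bundle of high rank on a curve, extended by something of higher phase.
In the other it is a second such bundle, extended by something of lower phase.
Lange's bound \cite{Lan} on subbundles of a general bundle then forces a destabilizing subobject and its quotient each to carry almost all of the mass, which is absurd.

\subsection*{Structure of article}
Section \ref{LV} recalls the stability conditions $\sigma_{a,b}$ and estimates the phases of vector bundles on subvarieties.
The existence theorem is proved in Section \ref{Stable}.
Section \ref{App} treats counting and the Teichm\"uller flow, and ends with the questions that our method leaves open.

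\subsection*{Notation and conventions}
Varieties are connected and defined over $\C$, and functors are derived.
We write $\DD_X=\mathrm{D^bCoh}(X)$, and $H$ for the hyperplane class.
A sheaf on a subvariety is often identified with its pushforward.
A sheaf $G$ on $\bP^N$ is $r$-regular if $H^i(G(r-i))=0$ for all $i>0$.
We fix a norm $\|\cdot\|$ on $\NN(X)_\R$.
The notation $f\asymp g$ means that $f/g$ lies between two positive constants for large values of the argument.


\section{Large volume stability conditions}\label{LV}

\subsection{Stability conditions on projective varieties}
We follow the notation of \cite{Bri}.
For a stability condition $\sigma=(Z,\PP)$, the largest and smallest phases of the Harder--Narasimhan (HN) factors of $F$ are $\phi^+(F)$ and $\phi^-(F)$.
For an interval $I$, the objects whose HN factors have phases in $I$ form an extension-closed subcategory $\PP(I)$.
The distance $d(\PP,\PP')$ of two slicings is the supremum of the differences of their functions $\phi^\pm$.
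We denote by $\Stab(X)$ the complex manifold of stability conditions on $\DD_X$ with the support property with respect to $\NN(X)$.

Let $A$ be the $N$-th power of an elliptic curve.
The double cover of $\bP^1$ by this curve induces a finite flat morphism
$$
f:A\longrightarrow(\bP^1)^N\longrightarrow\mathrm{Sym}^N\bP^1=\bP^N .
$$
The bundle $f^*\OO(1)$ is an external product of line bundles of degree $2$.
The next theorem collects the known results that we need.
Our parameters $(a,b)$ are half of those used on $A$ in the references.

\begin{Thm}[\cite{Li,LLL,Che}]\label{Known}
There are stability conditions on $A$ and $\bP^N$, with slicings $\PP^A_{a,b}$ and $\PP^{\bP}_{a,b}$, which depend continuously on $(a,b)\in\R_{>0}\times\R$ and have the following properties.
\begin{enumerate}
\item The central charge on $A$ is $-\int_Ae^{-(b+\sqrt{-1}a)f^*H}\ch$, and skyscraper sheaves are stable of phase $1$.
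An object $F$ lies in $\PP^\bP_{a,b}(\phi)$ if and only if $f^*F\in\PP^A_{a,b}(\phi)$.
\item In a flat family of sheaves on $\bP^N$, the function $\phi^+$ is upper semicontinuous and $\phi^-$ is lower semicontinuous.
\item For each $m\in\Z$ we have $d(\PP^\bP_{a,b},\PP^\bP_{a,b}\otimes\OO(m))\to0$ as $a\to\infty$, uniformly in $b$.
\item Let $\iota:X\hookrightarrow\bP^N$ be a smooth subvariety. For $a\gg0$ the formulas
$$
\PP_{a,b}(\phi)=\{F \ | \ \iota_*F\in\PP^\bP_{a,b}(\phi)\},\qquad
Z_{a,b}(F)=-\int_{\bP^N}e^{-(b+\sqrt{-1}a)H}\ch(\iota_*F)
$$
define points $\sigma_{a,b}$ of one connected component $\Stab^\dagger(X)\subset\Stab(X)$.
This component does not depend on $\iota$.
\end{enumerate}
\end{Thm}

Part (1) is \cite[Proposition 4.5, Theorem 5.6]{LLL}.
Part (2) is \cite[Lemma 8.21]{LLL}, which applies by \cite[Theorem 1.1]{LLL}.
Part (4) is \cite[Theorem 6.2]{LLL} together with \cite[Corollary B, Theorem E]{Che}.
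Part (3) is the rescaling argument of \cite[Section 5]{Li}, which runs as follows.
Tensoring with $f^*\OO(m)$ replaces $b$ by $b+m$, so we may assume $b\in[0,1]$.
The slicing $\PP^A_{k^2a,k^2b}$ is induced from $\PP^A_{a,b}$ via pushforward along multiplication by $k$, and inducing does not increase distances.
With $k=\lfloor\sqrt a\rfloor$, the distance in (3) is therefore at most
$$
d\big(\PP^A_{a/k^2,\,b/k^2},\PP^A_{a/k^2,\,(b+m)/k^2}\big),
$$
which tends to zero by uniform continuity on a compact set of parameters.

The functions $\phi^\pm$ are unchanged by $\iota_*$ and $f^*$.
We will also use that the connected group $\mathrm{PGL}(N+1)$ preserves $\PP^\bP_{a,b}$ \cite[Theorem 3.5.1]{Pol}.

\subsection{Phases of vector bundles}
For $x\in\R$ and $d\ge1$ we put
$$
\vartheta(x):=\frac1\pi\arg(x-b+\sqrt{-1}a)\in(0,1),\qquad \psi_d(x):=1-d\,\vartheta(x).
$$
The function $\psi_d$ is an increasing bijection from $\R$ to $(1-d,1)$, and $\psi_d'\le d/(\pi a)$.

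\begin{Lem}\label{Box}
Let $M=M_1\boxtimes\dots\boxtimes M_N$ be a sheaf on $A$, where $d$ of the factors are line bundles of degrees $e_1,\dots,e_d$ and the others are skyscraper sheaves.
Then $M$ is stable of phase $1-\sum_j\vartheta(e_j/2)$.
\end{Lem}

\begin{proof}
The sheaf $M$ is the image of a skyscraper sheaf under an external product of autoequivalences.
Skyscraper sheaves on an abelian variety are stable for every numerical stability condition (\cite[Theorem 1.1]{FLZ}, see also \cite[Theorem 5.1]{Li}), so $M$ is stable.
Its central charge is $-\prod_j(e_j-2b-2\sqrt{-1}a)$, which gives the phase modulo $2$.
Let $M'$ be obtained from $M$ by replacing one line bundle with a skyscraper sheaf.
There are non-zero morphisms $M\to M'$ and $M'\to M[1]$, so $\phi(M')-1\le\phi(M)\le\phi(M')$.
The formula follows by induction on $d$.
\end{proof}

The point of the next estimate is that its constants do not depend on $a$, $b$ or the twist $k$.

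\begin{Prop}\label{Phase}
Let $Y\subset\bP^N$ be a smooth subvariety of dimension $d\ge1$, and $G$ a non-zero vector bundle on $Y$.
\begin{enumerate}
\item If $G$ is $r$-regular, then $\phi^-(G)\ge\psi_d(-r-2N)$ for all $(a,b)$.
\item There is a constant $c$ such that, for all $(a,b)$ and all $k\in\Z$,
$$
\psi_d(k-c)\le\phi^-(G(k))\le\phi^+(G(k))\le\psi_d(k+c).
$$
\end{enumerate}
\end{Prop}

\begin{proof}
We first show that a linear subspace $\Pi$ of dimension $d$ satisfies
\begin{equation}\label{Linear}
\psi_d(k-N)\le\phi^-(\OO_\Pi(k))\le\phi^+(\OO_\Pi(k))\le\psi_d(k).
\end{equation}
Choose distinct points $p_1,\dots,p_{N-d}\in\bP^1$ which are not branch points of the double cover, and let $q_s,q_s'$ be the preimages of $p_s$.
By $\mathrm{PGL}(N+1)$-invariance we may assume that $\Pi\subset\mathrm{Sym}^N\bP^1$ consists of the divisors containing every $p_s$.
Then $f^{-1}(\Pi)$ is the scheme-theoretic intersection of the divisors $D_s=\sum_{j=1}^N\mathrm{pr}_j^*(q_s+q_s')$.

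We restrict $f^*\OO(k)$ to $D_1,D_2,\dots$ in turn.
Suppose that $M$ is a sheaf as in Lemma \ref{Box} whose skyscraper factors lie over $p_1,\dots,p_{s-1}$.
On the support of $M$, the divisor $D_s$ cuts out a Cartier divisor consisting of two fibers of each non-constant coordinate.
Hence $M$ is Tor-independent of $\OO_{D_s}$.
Removing these fibers one at a time, we filter $M|_{D_s}$ by sheaves of the same kind with one more skyscraper factor, in which each remaining degree has dropped by at most $2$.
By induction, $f^*\OO_\Pi(k)$ is filtered by sheaves with $d$ line bundle factors of degrees in $[2k-2N,2k]$.
Lemma \ref{Box} now gives (\ref{Linear}).

Next let $Y=\Pi$.
An $r$-regular bundle on $\Pi$ has a left resolution whose $j$-th term is a sum of copies of $\OO_\Pi(-r-j)$, for $0\le j\le d$.
It thus lies in the extension closure of the objects $\OO_\Pi(-r-j)[j]$.
This proves (1), and hence the lower bound in (2).
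Dualizing a resolution of $G^\vee$, we see that $G$ lies in the extension closure of finitely many objects $\OO_\Pi(l)[-j]$ with $j\ge0$.
This gives the upper bound.

In general, choose a linear subspace $\Pi'$ of dimension $N-d-1$ disjoint from $Y$, and a complementary subspace $\Pi$.
Then $\bP^N\setminus\Pi'$ is the total space of $\OO_\Pi(1)^{\oplus(N-d)}$, and the projection $p:Y\to\Pi$ is finite and flat.
The sheaf $G$ is determined by the vector bundle $p_*G$ together with the action of the fiber coordinates.
Multiplying this action by $t\in\C$, we obtain a flat family of sheaves $G_t$ on $\bP^N$.
Here $G_0=p_*G$, and $G_t$ is a $\mathrm{PGL}(N+1)$-translate of $G$ for $t\ne0$.
By Theorem \ref{Known} (2),
$$
\phi^-(p_*G(k))\le\phi^-(G(k))\le\phi^+(G(k))\le\phi^+(p_*G(k)).
$$
As $p_*G$ is $r$-regular whenever $G$ is, we are reduced to the previous case.
\end{proof}


\section{Stable objects}\label{Stable}

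\subsection{Stability criterion}
Our objects will be produced by the following form of the octahedral axiom.

\begin{Lem}\label{Glue}
Given exact triangles $G^-\to G^+\to T$ and $V\to W\to T$, there is an object $E$ which fits into exact triangles
\begin{equation}\label{Two}
V\longrightarrow E\longrightarrow G^+,\qquad G^-\longrightarrow E\longrightarrow W.
\end{equation}
\end{Lem}

\begin{proof}
Let $E[1]$ be the cone of the composition $G^+\to T\to V[1]$, and apply the octahedral axiom to this composition.
\end{proof}

For a stability condition $\sigma=(Z,\PP)$ and $\phi\in\R$, we consider the heart and the function
$$
\BB_\phi:=\PP(\phi-\tfrac12,\phi+\tfrac12],\qquad \lambda_\phi:=\Re(e^{-\sqrt{-1}\pi\phi}Z).
$$
The function $\lambda_\phi$ is additive and non-negative on $\BB_\phi$.

\begin{Prop}\label{Criterion}
Let $E$ fit into triangles (\ref{Two}) with $V,W,G^\pm\in\BB_\phi$, and let $Z(E)\in\R_{>0}e^{\sqrt{-1}\pi\phi}$.
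Assume the following.
\begin{enumerate}
\item $G^-\in\PP(<\phi)$ and $G^+\in\PP(>\phi)$.
\item Every non-zero semistable subobject $F$ of $W$ in $\BB_\phi$ of phase $\ge\phi$ satisfies $\lambda_\phi(F)>\frac12|Z(E)|$.
\item Every non-zero semistable quotient $Q$ of $V$ in $\BB_\phi$ of phase $\le\phi$ satisfies $\lambda_\phi(Q)>\frac12|Z(E)|$.
\end{enumerate}
Then $E$ is stable of phase $\phi$.
\end{Prop}

\begin{proof}
The object $E$ lies in $\BB_\phi$.
If it is not stable, there is an exact sequence $0\to E'\to E\to E''\to0$ in $\BB_\phi$ with $0\ne E'\in\PP(\ge\phi)$ and $0\ne E''\in\PP(\le\phi)$.
Since $\Hom(E',G^-)=0$, the composition $E'\to W$ is non-zero.
Its image is a quotient of $E'$ and so lies in $\PP(\ge\phi)$.
Applying (2) to the first HN factor of the image, we get $\lambda_\phi(E')>\frac12|Z(E)|$.
Similarly $\Hom(G^+,E'')=0$, so $V\to E''$ is non-zero.
Applying (3) to the last HN factor of its image, we get $\lambda_\phi(E'')>\frac12|Z(E)|$.
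This contradicts $\lambda_\phi(E')+\lambda_\phi(E'')=|Z(E)|$.
\end{proof}

\subsection{Bundles on a curve}
Let $i:C\hookrightarrow X$ be a smooth curve of genus $g\ge2$ with ideal sheaf $I_C$.
We say that $\sigma\in\Stab(X)$ is \emph{adapted} to $C$ if
$$
I_C\otimes\PP(\phi)\subset\PP(\ge\phi-\tfrac14)\quad\text{for all }\phi\in\R.
$$
This implies $\OO_C\otimes\PP(\phi)\subset\PP(\ge\phi)$.
Under the latter condition, Polishchuk \cite[Corollary 2.2.2]{Pol} proved that the categories $\{F \ | \ i_*F\in\PP(\phi)\}$ form a stability condition $\sigma|_C$ on $\DD_C$ with central charge $Z\circ i_*$.
It has the support property because $i_*:\NN(C)\to\NN(X)$ is injective.
By Macr\`i \cite[Theorem 2.7]{Mac}, it lies in the $\widetilde{\GL^+(2,\R)}$-orbit of slope stability.
Thus $i_*F$ is $\sigma$-semistable if and only if $F$ is a shift of a torsion sheaf or of a semistable bundle.

\begin{Lem}\label{Restrict}
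Let $\sigma$ be adapted to $C$, and let $W\in\DD_C$ satisfy $i_*W\in\BB_\phi$.
\begin{enumerate}
\item A non-zero semistable subobject of $i_*W$ of phase $\ge\phi$ is of the form $i_*F'$ with $\Hom(F',W)\ne0$.
\item A non-zero semistable quotient of $i_*W$ of phase $\le\phi$ is of the form $i_*Q'$ with $\Hom(W,Q')\ne0$.
\end{enumerate}
\end{Lem}

\begin{proof}
We write $\mathcal H^j$ for cohomology with respect to $\BB_\phi$ and to the corresponding heart of $\sigma|_C$.
These functors commute with $i_*$.

Let $F$ be a subobject as in (1), and put $F'=\mathcal H^0(i^*F)$.
By adjunction the inclusion factors as $F\to i_*F'\to i_*W$, where the second arrow comes from $C$.
So the first arrow is injective and the second is non-zero.
By the triangle $I_C\otimes F\to F\to i_*i^*F$, the cokernel of the first arrow embeds in $\mathcal H^1(I_C\otimes F)$.
This object vanishes because $I_C\otimes F\in\PP(\ge\phi-\frac14)$.

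Let $Q$ be a quotient as in (2), and put $Q'=\mathcal H^0(i^!Q)$.
The surjection factors as $i_*W\to i_*Q'\to Q$, where the first arrow comes from $C$.
By the triangle $i_*i^!Q\to Q\to\RHom(I_C,Q)$, the kernel of $i_*Q'\to Q$ is a quotient of $\mathcal H^{-1}(\RHom(I_C,Q))$.
For $F\in\PP(>\phi+\frac14)$ we have $\Hom(I_C\otimes F,Q)=0$.
Hence $\RHom(I_C,Q)\in\PP(\le\phi+\frac14)$, and the kernel vanishes.
\end{proof}

We call a bundle $W$ of rank $r$ on $C$ \emph{general} if every subsheaf $W'$ of rank $r'>0$ satisfies
\begin{equation}\label{Lange}
\mu(W)-\mu(W')\ge(g-1)(1-r'/r).
\end{equation}
Equivalently, $\mu(W'')-\mu(W)\ge(g-1)(1-r''/r)$ for every quotient $W''$ of rank $r''>0$.
General bundles are stable.
By Lange \cite[Satz 2.2]{Lan}, they form a non-empty open substack of the irreducible stack of bundles of any given rank and degree.

\begin{Lem}\label{Pair}
Let $T_0,T_1$ be vector bundles on $C$, possibly zero.
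Let $\alpha,\beta\in\NN(C)$ be such that $\alpha-[T_1]=\beta-[T_0]$ and this class has positive rank.
Assume that all HN slopes of $T_0$ are greater than $\mu(\beta)+2g-1$, and all HN slopes of $T_1$ are less than $\mu(\alpha)-2g+1$.
Then there are general bundles $V,W$ of classes $\alpha,\beta$ and an exact triangle
$$
V\longrightarrow W\longrightarrow T_0\oplus T_1[1].
$$
\end{Lem}

\begin{proof}
Consider the bundles $U$ of class $\beta-[T_0]$ for which there is an extension $0\to U\to W\to T_0\to0$ with $W$ general.
They form an open substack.
Indeed, $H^1$ commutes with base change on a curve, so an extension class spreads out locally over any family of bundles through $U$, and generality of $W$ is an open condition.

This substack is non-empty.
Take any general $W$ of class $\beta$.
For $p\in C$ the group $H^1(W^\vee\otimes T_0(-p))$ is dual to $\Hom(T_0(-p),W\otimes\omega_C)$, which vanishes by the assumption on slopes.
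So $W^\vee\otimes T_0$ is globally generated.
Since $\rank\,W>\rank\,T_0$, the non-surjective maps between fibers have codimension at least $2$, and a generic morphism $W\to T_0$ is surjective.

By duality, the bundles $U$ of the same class admitting an extension $0\to T_1\to V\to U\to0$ with $V$ general also form a non-empty open substack.
By irreducibility some $U$ has both properties.
The composition $V\to U\to W$ has kernel $T_1$ and cokernel $T_0$, and its cone splits because $C$ is a smooth curve.
\end{proof}

\subsection{Brackets}
From now on $X\subset\bP^N$ is smooth of dimension $n\ge2$.
We make some choices which do not depend on $(a,b)$.

Take a finite list of vector bundles on $X$ which contains $\OO_X$ and generates $\NN(X)$.
Write their direct sum as a quotient of a sum of copies of some $\OO_X(-l)$, and add the kernel to the list.
For the resulting list $\GG$, the class $\sum_{G\in\GG}[G]$ is a multiple of $[\OO_X(-l)]$.

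We next choose smooth subvarieties $X=X_n\supset X_{n-1}\supset\dots\supset X_1=C$ by descending induction.
Given $X_j$ with $j\ge2$, fix an integer $c_j>2N$ such that, for each $G\in\GG$, the bundle $G|_{X_j}$ is $(c_j-2N)$-regular and satisfies Proposition \ref{Phase} (2) with $c=c_j$.
Then fix $m_j\ge2c_j+2$ and a smooth divisor $X_{j-1}\in|\OO_{X_j}(m_j)|$.
We take $m_2$ so large that $C$ has genus $g\ge2$.

\begin{Lem}\label{Adapted}
If $a$ is large, independently of $b$, then every $\sigma\in\Stab(X)$ with $d(\PP,\PP_{a,b})<\frac1{16}$ is adapted to $C$.
\end{Lem}

\begin{proof}
By the Koszul resolution, $I_C\otimes F$ lies in the extension closure of the objects $F(-m)[j]$ with $j\ge0$ and $0<m\le m_2+\dots+m_n$.
Theorem \ref{Known} (3) gives $I_C\otimes\PP_{a,b}(\phi)\subset\PP_{a,b}(\ge\phi-\frac18)$ for large $a$.
Passing from $\PP$ to $\PP_{a,b}$ and back costs at most $\frac18$ more.
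\end{proof}

Let $\delta$ be the degree of $C$, and $2\kappa$ the degree of its normal bundle in $\bP^N$.
By the Grothendieck--Riemann--Roch theorem, a bundle $W$ on $C$ satisfies
$$
Z_{a,b}(i_*W)=\rank(W)\big(\kappa-\mu(W)+\delta(b+\sqrt{-1}a)\big).
$$
Skyscraper sheaves have phase $1$.
Hence the $\sigma_{a,b}|_C$-semistable objects of phase $\theta\in(0,1)$ are the semistable bundles of slope
$$
\mu_\theta:=\delta\,\psi_1^{-1}(\theta)+\kappa .
$$

\begin{Def}
Let $\theta\in(0,1)$ and $s\in\{0,1\}$.
A \emph{bracket} of type $s$ at $\theta$ is an exact triangle $G^-\to G^+\to i_*T[s]$ in $\DD_X$, with $T$ a vector bundle on $C$, such that
\begin{equation}\label{Straddle}
G^-\in\PP_{a,b}(\theta-\tfrac14,\theta),\qquad G^+\in\PP_{a,b}(\theta,\theta+\tfrac14),
\end{equation}
and every HN slope $\mu$ of $T$ satisfies $(-1)^s(\mu-\mu_\theta)>2g$.
Its \emph{class} is the image of $[G^-]$ in the group $\Gamma:=\NN(X)/i_*\NN(C)$.
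\end{Def}

No semistability is required of $G^\pm$, which is why brackets are easy to find.

\begin{Prop}\label{Brackets}
There is a constant $a_0$ such that, for all $a\ge a_0$, $b\in\R$ and $\theta\in(0,1)$, the classes of finitely many brackets at $\theta$ generate $\Gamma$ as a monoid.
\end{Prop}

\begin{proof}
In this proof, ``large $a$'' means larger than a constant independent of $b$ and $\theta$.

\emph{Step 1: choice of twists.}
Fix $s\in\{0,1\}$.
Put $x_1=\psi_1^{-1}(\theta)$, and for $2\le j\le n$ put
$$
x_j:=\psi_j^{-1}(\theta-s)=b+a\cot(y/j),\qquad y:=\pi(1-\theta+s)\in(0,2\pi).
$$
From $\cot(t/2)-\cot t=1/\sin t$ and $-\cot't\ge t^{-2}$ we obtain
\begin{equation}\label{Gaps}
(-1)^s(x_2-x_1)=\frac a{\sin\pi\theta}\ge a,\qquad x_{j+1}-x_j\ge\frac ay\ge\frac a{2\pi}\quad(2\le j<n).
\end{equation}
Let $k_j:=\lfloor x_j\rfloor+c_j+1$ for $2\le j\le n$, so that
$$
k_j-m_j+c_j<x_j<k_j-c_j .
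$$
Recall that $\psi_j'\le n/(\pi a)$.
For large $a$ and all $G\in\GG$, Proposition \ref{Phase} (2) therefore shows that the first two terms of the triangle
\begin{equation}\label{Start}
G|_{X_j}(k_j-m_j)[s]\longrightarrow G|_{X_j}(k_j)[s]\longrightarrow G|_{X_{j-1}}(k_j)[s]
\end{equation}
satisfy (\ref{Straddle}).

\emph{Step 2: lowering the dimension of the third term.}
Let $2\le j<n$.
Suppose that $G^-\to G^+\to T[s]$ is a triangle satisfying (\ref{Straddle}), where $T$ is a sum of copies of $G|_{X_j}(k_{j+1})$ for some $G\in\GG$.
By (\ref{Gaps}), the bundle $T(-k_j)$ is $0$-regular for large $a$.
Evaluation of sections gives an exact sequence of vector bundles on $X_j$,
$$
0\longrightarrow K\longrightarrow L\longrightarrow T\longrightarrow0,\qquad L:=H^0(T(-k_j))\otimes\OO_{X_j}(k_j).
$$
Put $r=c_j-2N\ge1$.
We claim that $K(-k_j)$ is $r$-regular.
The sheaf $\OO_{X_j}$ is $r$-regular, so $H^q(L(-k_j+r-q))=0$ for $q\ge1$.
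The $0$-regularity of $T(-k_j)$ implies that $H^{q-1}(T(-k_j+r-q))=0$ for $q\ge2$, and that $H^0(L(-k_j+r-1))\to H^0(T(-k_j+r-1))$ is surjective.
The claim follows from the long exact sequence.
By Proposition \ref{Phase} (1),
$$
\phi^-(K[s])\ge\psi_j(k_j-c_j)+s>\theta .
$$
On the other hand, $K[s]$ is an extension of $L[s]$ by $T[s-1]$.
We have $\phi^+(L[s])<\theta+\frac14$ by Step 1, and for large $a$
$$
\phi^+(T[s-1])\le\psi_j(k_{j+1}+c_j)+s-1<\psi_{j+1}(k_{j+1}+c_j)+s<\theta+\tfrac14 .
$$
Thus $K[s]\in\PP_{a,b}(\theta,\theta+\frac14)$.

Lemma \ref{Glue} gives an object $G_1^+$ with triangles $K[s]\to G_1^+\to G^+$ and $G^-\to G_1^+\to L[s]$.
Composing the last arrow with restriction to $X_{j-1}$, we define $G_1^-$ by a triangle
\begin{equation}\label{Next}
G_1^-\longrightarrow G_1^+\longrightarrow L|_{X_{j-1}}[s].
\end{equation}
By the octahedral axiom, $G_1^-$ is an extension of $L(-m_j)[s]$ by $G^-$.
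Hence $G_1^\pm$ satisfy (\ref{Straddle}).
Moreover $L|_{X_{j-1}}$ is a sum of copies of $\OO_{X_{j-1}}(k_j)$.
As $\OO_X\in\GG$, the triangle (\ref{Next}) has the same form as the one we began with, with $j$ replaced by $j-1$.

Starting from (\ref{Start}) and repeating this step, we reach a triangle whose third term is a sum of copies of $G'|_C(k_2)[s]$ for some $G'\in\GG$.
The HN slopes of $G'|_C(k_2)$ differ from $\delta x_2$ by a bounded amount.
By (\ref{Gaps}), the triangle is a bracket of type $s$ for large $a$.
Its class has the form
\begin{equation}\label{Class}
\xi(j,G,s)=(-1)^s\Big([G|_{X_j}(k_j-m_j)]+\sum_{2\le h<j}e_h[\OO_{X_h}(k_h-m_h)]\Big)
\end{equation}
with integers $e_h$. Here the twists $k_h$ depend on $s$.

\emph{Step 3: generation.}
Let $S\subset\Gamma$ be the monoid generated by the finitely many classes (\ref{Class}).
Take $s=0$.
By induction on $j$, the group generated by $S$ contains every $[\OO_{X_j}(k_j-m_j)]$.
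It then contains $[G(k_n-m_n)]$ for every $G\in\GG$, and so it is $\Gamma$.

Let $w$ be a linear form on $\NN(X)_\R$ which vanishes on $i_*\NN(C)$ and is non-negative on $S$.
Let $\Lambda_j\subset\NN(X)_\R$ be the span of the classes with Chern characters $H^{n-j},\dots,H^n$.
Then $\Lambda_1=i_*\NN(C)_\R$.
Modulo $\Lambda_{j-1}$, the class $\xi(j,\OO_X,s)$ equals $(-1)^s[\OO_{X_j}]$, which spans $\Lambda_j/\Lambda_{j-1}$.
Using both values of $s$, we see by induction that $w$ vanishes on $\Lambda_n$.
For $s=0$, the numbers $w(G(k_n-m_n))$ with $G\in\GG$ are then non-negative, and their sum is zero by the choice of $\GG$.
They all vanish, so $w=0$.

It follows that the rational polyhedral cone spanned by $S$ is all of $\Gamma_\R$.
For $\xi\in S$, we can therefore find an integer $l>0$ with $-l\xi\in S$, after clearing denominators and torsion.
Then $-\xi=(l-1)\xi-l\xi\in S$.
So $S$ is a group, and $S=\Gamma$.
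\end{proof}

\subsection{Existence theorem}
We enlarge $a_0$ so that Theorem \ref{Known} (4) and Lemma \ref{Adapted} apply for $a\ge a_0$.

\begin{Thm}\label{Existence}
Let $a\ge a_0$ and $b\in\R$.
Let $\gamma\in\NN(X)_\R$ have Chern character $xH^{n-1}+yH^n$ with $x\ne0$.
Then there are an open cone $\CC\ni\gamma$, a neighborhood $\mathcal U\subset\Stab(X)$ of $\sigma_{a,b}$ and a constant $R_0$ with the following property.
For every $\sigma\in\mathcal U$, every $v\in\CC\cap\NN(X)$ with $\|v\|\ge R_0$ is the class of a $\sigma$-stable object.
\end{Thm}

\begin{proof}
The shift functor changes the sign of a class.
After rescaling, we may thus assume that $\gamma$ is the pushforward of the real class of rank $1$ and degree $\mu_\theta$ on $C$, for some $\theta\in(0,1)$.
Consider sequences $\sigma_l=(Z_l,\PP_l)\to\sigma_{a,b}$ and $v_l\in\NN(X)$ with
$$
\|v_l\|\to\infty,\qquad v_l/\|v_l\|\to\gamma/\|\gamma\| .
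$$
It suffices to construct a $\sigma_l$-stable object of class $v_l$ for all large $l$.

Fix finitely many brackets as in Proposition \ref{Brackets}.
Their classes generate $\Gamma$ as a monoid, so each element of $\Gamma$ is a sum of these classes in which the number of terms is bounded by an affine function of its norm in $\Gamma_\R$.
The image of $v_l$ in $\Gamma_\R$ has norm $o(\|v_l\|)$.
Taking the direct sum of $o(\|v_l\|)$ of our brackets, we obtain a triangle
$$
G_l^-\longrightarrow G_l^+\longrightarrow i_*(T_{0,l}\oplus T_{1,l}[1])
$$
and a class $\beta_l\in\NN(C)$ with $v_l=[G_l^-]+i_*\beta_l$.
Let $r_l$ be the rank of $\beta_l$, and put $\alpha_l=\beta_l-[T_{0,l}]+[T_{1,l}]$.
The classes of $G_l^-$, $T_{0,l}$ and $T_{1,l}$ have size $o(\|v_l\|)$.
Therefore $r_l\to\infty$, and
$$
v_l/r_l\to\gamma,\qquad \rank(\alpha_l)/r_l\to1,\qquad \mu(\alpha_l)\to\mu_\theta,\qquad \mu(\beta_l)\to\mu_\theta .
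$$
By the slope condition on brackets, Lemma \ref{Pair} applies for large $l$.
It gives general bundles $V_l,W_l$ of classes $\alpha_l,\beta_l$ and a morphism $V_l\to W_l$ with cone $T_{0,l}\oplus T_{1,l}[1]$.
Lemma \ref{Glue} then gives an object $E_l$ of class $v_l$ with triangles
$$
i_*V_l\longrightarrow E_l\longrightarrow G_l^+,\qquad G_l^-\longrightarrow E_l\longrightarrow i_*W_l .
$$

Choose $\phi_l\to\theta$ with $Z_l(v_l)\in\R_{>0}e^{\sqrt{-1}\pi\phi_l}$.
We check the hypotheses of Proposition \ref{Criterion} for $\sigma_l$ and $\phi_l$, when $l$ is large.
Only finitely many brackets occur, the inequalities in (\ref{Straddle}) are strict, and $d(\PP_l,\PP_{a,b})\to0$.
Hence
$$
G_l^-\in\PP_l(\phi_l-\tfrac12,\phi_l),\qquad G_l^+\in\PP_l(\phi_l,\phi_l+\tfrac12),
$$
which gives hypothesis (1).
By Lemma \ref{Adapted}, $\sigma_l$ is adapted to $C$.
So $i_*V_l$ and $i_*W_l$ are $\sigma_l$-semistable.
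Their phases tend to $\theta$, and in particular they lie in $\BB_{\phi_l}$.

Let $F\subset i_*W_l$ be a non-zero semistable subobject of phase $\ge\phi_l$.
The error terms below are uniform in $F$.
The phase of $F$ is at most that of $i_*W_l$, so it is $\theta+o(1)$.
By Lemma \ref{Restrict}, we have $F=i_*F'$ with a non-zero morphism $F'\to W_l$.
The stability conditions $\sigma_l|_C$ and $\sigma_{a,b}|_C$ have the same semistable objects, with phases differing by $o(1)$.
Thus $F'$ is a semistable bundle of slope $\mu_\theta+o(1)$.
Its image in $W_l$ has slope at least $\mu(F')=\mu(W_l)+o(1)$.
By (\ref{Lange}), the image has rank $(1-o(1))r_l$.
Consequently
$$
\lambda_{\phi_l}(F)=\rank(F')\big(|Z_{a,b}(\gamma)|+o(1)\big)\ge(1-o(1))\,r_l\,|Z_{a,b}(\gamma)|=(1-o(1))\,|Z_l(v_l)|,
$$
which gives hypothesis (2).

Likewise, a non-zero semistable quotient $Q$ of $i_*V_l$ of phase $\le\phi_l$ equals $i_*Q'$, where $Q'$ is a semistable bundle of slope $\mu_\theta+o(1)$ with a non-zero morphism $V_l\to Q'$.
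The image is a quotient of $V_l$ of slope at most $\mu(V_l)+o(1)$.
It has rank $(1-o(1))r_l$ because $V_l$ is general.
The same estimate gives hypothesis (3), and $E_l$ is $\sigma_l$-stable.
\end{proof}

\begin{Ex}
Let $X$ be a K3 surface.
For generic $\sigma\in\Stab^\dagger(X)$, a primitive Mukai vector $v$ carries a stable object exactly when $v^2\ge-2$ \cite{Yos,BM}.
The class $\gamma$ in Theorem \ref{Existence} has $\gamma^2=x^2H^2>0$, so the two results agree.
This example also shows that the condition $x\ne0$ cannot be dropped, since every open cone around the class of a point contains vectors of negative square.
\end{Ex}


\section{Applications}\label{App}

We keep the assumption $\dim X=n\ge2$. Note that $\rho\ge n+1\ge3$.

\subsection{Counting stable classes}
For an interval $I\subset\R$, let $N_\sigma(R,I)$ be the number of classes $v$ with $|Z(v)|\le R$ which are represented by a $\sigma$-stable object with phase in $I$.

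\begin{Cor}\label{Count}
Let $a\ge a_0$, $b\in\R$, and let $I$ be a non-empty open interval.
Then
$$
N_\sigma(R,I)\asymp R^\rho
$$
for every $\sigma$ in a neighborhood of $\sigma_{a,b}$ in $\Stab(X)$.
The same holds if we count semistable objects.
\end{Cor}

\begin{proof}
By the support property, the semistable classes with $|Z(v)|\le R$ lie in a ball of radius $O(R)$.
This gives the upper bound.
For the lower bound, choose $\theta\in I\setminus\Z$.
The central charge $Z_{a,b}$ maps $i_*\NN(C)_\R$ isomorphically onto $\C$, and sends the class of a point to $-1$.
Theorem \ref{Existence} therefore applies to the preimage $\gamma$ of $e^{\sqrt{-1}\pi\theta}$.
After shrinking $\CC$ and $\mathcal U$, each stable object that it provides has an even shift with phase in $I$.
An open cone contains $\asymp R^\rho$ lattice points of norm at most $R$, and the result follows.
\end{proof}

\begin{Rem}
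The estimate $N_\sigma(R)\asymp R^\rho$ is preserved by autoequivalences and by $\widetilde{\GL^+(2,\R)}$.
It does not hold on the whole of $\Stab(X)$ in general.
On $\bP^n$, a full exceptional collection with widely separated phases defines a stability condition with finitely many stable objects up to shift (cf.\ \cite{Mac}).
\end{Rem}

\subsection{Teichm\"uller flow}
The diagonal subgroup of $\widetilde{\SL(2,\R)}$ defines the \emph{Teichm\"uller flow} $g_t$ on $\Stab^\dagger(X)$.
The stability condition $g_t\sigma$ has the same semistable objects as $\sigma$, and its central charge is
$$
Z_t=e^t\,\Re Z+\sqrt{-1}\,e^{-t}\,\Im Z .
$$
Let $\Aut^\dagger$ be the group of autoequivalences preserving $\Stab^\dagger(X)$.
The Lebesgue measure on $\Hom(\NN(X),\C)$ pulls back to a measure invariant under $g_t$ and $\Aut^\dagger$.
It descends to a locally finite measure $\mathsf m$ on the orbifold $\Aut^\dagger\backslash\Stab^\dagger(X)$ (see \cite[Section 3]{Smi}).
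We say that $\sigma$ \emph{diverges forward} if, for every compact $K\subset\Stab^\dagger(X)$, we have $g_t\sigma\notin\Aut^\dagger\cdot K$ for all $t\gg0$.
Backward divergence is defined in the same way.

For $\eta\in\Hom(\NN(X),\C)$, let $\|\eta\|_\sigma$ be the supremum of $|\eta(E)|/|Z(E)|$ over the $\sigma$-semistable objects $E$.
These norms are uniformly equivalent when $\sigma$ ranges over a compact set \cite[Lemma 6.2]{Bri}.
The next argument is modelled on Masur's criterion \cite{Mas3}, according to which failure of unique ergodicity forces a Teichm\"uller ray to diverge.

\begin{Prop}\label{Open}
For $a\ge a_0$, every $\sigma$ in a neighborhood of $\sigma_{a,b}$ diverges forward.
\end{Prop}

\begin{proof}
Let $\Delta(\sigma)\subset\NN(X)_\R$ be the closed convex hull of the vectors $[E]/|Z(E)|$, where $E$ is $\sigma$-semistable.
Its volume is invariant under $\Aut^\dagger$ and bounded on compact sets.
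It suffices to show that the volume of $\Delta(g_t\sigma)$ tends to infinity.

Apply Theorem \ref{Existence} to the class $\gamma\in i_*\NN(C)_\R$ with $Z_{a,b}(\gamma)=\sqrt{-1}$.
For $\sigma$ near $\sigma_{a,b}$, there are $\gamma'\in\CC$ with $Z(\gamma')=\sqrt{-1}$ and a ball $D$ around the origin of $\ker Z\cong\R^{\rho-2}$ with $\gamma'+D\subset\CC$.
The rays through stable classes are dense in $\CC$, so $\Delta(g_t\sigma)$ contains $\pm e^t(\gamma'+D)$.
The convex hull of these two sets lies in the hyperplane $\{\Re Z=0\}$, where its volume is a positive constant times $e^{(\rho-1)t}$.
Fix a semistable object $E$ with $\Re Z(E)\ne0$.
For $t\ge0$, the distance from $[E]/|Z_t(E)|$ to the hyperplane is at least a positive constant times $e^{-t}$.
The volume of $\Delta(g_t\sigma)$ is thus at least a positive constant times $e^{(\rho-2)t}$.
\end{proof}

To pass from an open set to the whole component, we use Hopf's argument \cite{Hop}.

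\begin{Thm}\label{Diverge}
Almost every $\sigma\in\Stab^\dagger(X)$ diverges both forward and backward.
\end{Thm}

\begin{proof}
Let $\RR^+$ and $\RR^-$ be the sets of points which do not diverge forward and backward, respectively.
Thus $\sigma\in\RR^\pm$ if and only if there is a relatively compact open set $K$ such that $g_{\pm k}\sigma\in\Omega:=\Aut^\dagger\cdot K$ for infinitely many integers $k>0$.
Countably many $K$ suffice, so $\RR^\pm$ are Borel sets.

We first check that $\RR^+$ and $\RR^-$ agree up to a null set.
Given $K$, let $\Omega_0$ be the set of $\sigma\in\Omega$ with $g_{-k}\sigma\notin\Omega$ for all integers $k>0$.
The sets $g_k\Omega_0$ are disjoint and $\Aut^\dagger$-invariant.
Measuring their images in the quotient, we get
$$
\sum_{k>0}\mathsf m(\Omega_0\cap g_{-k}\Omega)=\sum_{k>0}\mathsf m(g_k\Omega_0\cap\Omega)\le\mathsf m(\Omega)<\infty .
$$
By the Borel--Cantelli lemma, almost every point of $\Omega_0$ returns to $\Omega$ only finitely often.
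Each point of $\RR^+\setminus\RR^-$ is an integer time translate of a point of some $\Omega_0$ which returns infinitely often.
So $\RR^+\setminus\RR^-$ is null, and by symmetry so is $\RR^-\setminus\RR^+$.

We next show that membership in $\RR^+$ is locally independent of $\Im Z$.
By the deformation theorem (\cite[Theorem 7.1]{Bri}, \cite[Lemma 4.5]{Bri2}), there is an absolute constant $\epsilon>0$ such that the ball $\{Z+\eta \ | \ \|\eta\|_\sigma\le4\epsilon\}$ lifts homeomorphically to a compact neighborhood of $\sigma$.
Let $B(\sigma)$ be the lift of the ball of radius $\epsilon$.
For $\tau$ close to $\sigma$, the set $B(\tau)$ contains $\sigma$ and is contained in this compact neighborhood.
In particular, $\bigcup_{\tau\in K}B(\tau)$ is relatively compact when $K$ is.

Suppose that $\sigma'\in B(\sigma)$ has central charge $Z+\sqrt{-1}\eta$ with $\eta$ real.
For $t\ge0$ we have $|Z_t|\ge e^{-t}|Z|$, and hence
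$$
\|e^{-t}\eta\|_{g_t\sigma}\le\|\eta\|_\sigma\le\epsilon .
$$
By uniqueness of lifts of paths, $g_t\sigma'\in B(g_t\sigma)$.
So $\sigma\in\RR^+$ implies $\sigma'\in\RR^+$.
When the two points are close enough we can exchange their roles.

Consequently, in a chart which is a product of balls in the coordinates $(\Re Z,\Im Z)$, the indicator function of $\RR^+$ depends only on $\Re Z$.
Similarly that of $\RR^-$ depends only on $\Im Z$.
The two functions agree almost everywhere, so by Fubini's theorem they are almost everywhere constant on the chart.
Since $\Stab^\dagger(X)$ is connected, the constant is the same on all charts.
It is zero by Proposition \ref{Open}.
\end{proof}

\subsection{Volume}
Smith's hypothesis \cite[Hypothesis 3.6]{Smi} asks for a slice to the action of $\R$ by rescaling, which is invariant under $\widetilde{\SL(2,\R)}$ and whose quotient by autoequivalences has finite measure.
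Here a subset of the slice is measured by the cone over it.

For a Calabi--Yau manifold of odd dimension there is a natural normalization.
Let $\mathfrak b$ be the bilinear form on $\Hom(\NN(X),\C)$ inverse to the Euler form, as introduced by Fan--Kanazawa--Yau \cite[Section 3.2]{FKY}, and put $\vol(\sigma):=|\mathfrak b(Z,\overline Z)|$.
Since $\mathfrak b$ is skew-symmetric, we have $\vol(\sigma)=2|\mathfrak b(\Re Z,\Im Z)|$, which is $\widetilde{\SL(2,\R)}$-invariant.
It plays the role of the area of a flat surface.

\begin{Cor}\label{Volume}
Smith's hypothesis fails for $\Stab^\dagger(X)$ whenever $\dim X\ge2$.
If $X$ has trivial canonical bundle and odd dimension $n\ge3$, then
$$
\Aut^\dagger\backslash\{\sigma\in\Stab^\dagger(X) \ | \ \vol(\sigma)=1\}
$$
has infinite measure, and so does each of its flow-invariant subsets of positive measure.
\end{Cor}

\begin{proof}
Suppose that the quotient of a slice, or of the locus $\vol=1$, has a flow-invariant subset of finite positive measure.
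By the Poincar\'e recurrence theorem, almost every point of this subset fails to diverge.
Rescaling commutes with the flow and with $\Aut^\dagger$, so $\RR^+$ has positive measure.
This contradicts Theorem \ref{Diverge}.
Finally, the locus $\vol=1$ has positive measure because $\mathfrak b$ is non-degenerate.
\end{proof}

We have determined the order of growth of $N_\sigma(R)$, but not a leading constant.
We do not know whether $N_\sigma(R)/R^\rho$ has a limit in dimension at least three.
For a Calabi--Yau threefold, it would also be interesting to know whether the Donaldson--Thomas invariants are non-zero for a positive proportion of the classes in Theorem \ref{Existence}.
Non-emptiness of the moduli spaces does not by itself imply this.

\end{document}
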